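\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem*{thrma}{Theorem A}
\newtheorem*{thrmb}{Theorem B}
\newtheorem*{thrmc}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\newtheorem{ex}[thrm]{Example}
\newtheorem{rmk}[thrm]{Remark}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\numberwithin{equation}{section}

\begin{document}

\title{Very ampleness of adjoint bundles and loss of volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be an ample line bundle on a smooth complex projective variety $X$ of dimension $n$, and suppose that $\tau L-K_X$ is nef. We show that $K_X+mL$ is very ample for $m$ of order $\tau^{1/4}$ when $n=3$, of order $\tau^{1/3}$ when $n=4$, and of order $\tau^{(1-1/\sqrt{2n})^2}$ in general. In dimensions three and four we also give bounds that involve only intersection numbers of $K_X$ and $L$. We do not obtain a bound depending on $n$ alone.
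\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n$, and let $L$ be an ample line bundle on $X$. A line bundle $M$ is \emph{$s$-jet ample} if the evaluation map
\begin{equation}\label{eq:jets}
H^0(X,M)\longrightarrow\bigoplus_{i=1}^r M\otimes\mathcal O_X/\mathfrak m_{x_i}^{s_i+1}
\end{equation}
is onto for all distinct points $x_1,\dots,x_r$ and all integers $s_i\geq0$ with $\sum(s_i+1)=s+1$. For $s=0$ this is global generation, and for $s=1$ it is very ampleness.

Fujita conjectured that $K_X+mL$ is globally generated for $m\geq n+1$ and very ample for $m\geq n+2$. Angehrn and Siu \cite{AS} proved global generation and separation of points with bounds quadratic in $n$. Han \cite{Han} has recently given a linear bound, and a proof of the freeness conjecture appears in the preprint \cite{OAI}. Tangent vectors are much less understood; see \cite{Dao} for a recent list of known cases. Already for $n=3$, no bound for very ampleness is known that is independent of $(X,L)$.

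This paper falls short of such a bound. It shows instead that the dependence on $(X,L)$ is much weaker than in the published estimates. We measure the size of $K_X$ by a real number $\tau\geq1$ such that $\tau L-K_X$ is nef. This is an upper bound for the \emph{canonical slope} of \cite{Bau}.

\begin{defn}
For $n\geq3$ put
$$\gamma_n:=\max_{1\leq q\leq n-1}\ \frac q{n-q}\sum_{j=q+1}^{n-1}\frac1j .$$
\end{defn}

\noindent The first values are $\gamma_3=\frac14$, $\gamma_4=\frac13$, $\gamma_5=\frac7{18}$, $\gamma_6=\frac9{20}$ and $\gamma_7=\frac{22}{45}$. In general $\gamma_n\leq(1-1/\sqrt{2n})^2$, by Lemma \ref{lem:gamma}.

\subsection{Examples}

\begin{ex}[Surfaces]
For $n=2$ the conjecture follows from Reider's theorem \cite{Rei}. It cannot be deduced from a uniform lower bound on Seshadri constants, since Miranda's examples \cite[Example 5.2.1]{Laz} show that there is none.
\end{ex}

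\begin{ex}[Double covers]\label{ex:double}
Let $f:X\to\mathbb P^n$ be the double cover branched along a smooth hypersurface of degree $2r$ with $r\geq n+2$, and let $L=f^*\mathcal O(1)$. Then $K_X=\tau L$ with $\tau=r-n-1$, and $mL$ is not very ample for $m\leq\tau+n$. (Indeed $f_*\mathcal O_X=\mathcal O\oplus\mathcal O(-r)$, so for $m<r$ all sections of $mL$ come from $\mathbb P^n$.)
\end{ex}

\subsection{The main results}
In the three statements, $F$ is an arbitrary nef line bundle.

\begin{thrma}[Canonical slope]
For $n\geq3$ and $s\geq0$ there is an effective constant $C(n,s)$ with the following property. If $\tau\geq1$ and $\tau L-K_X$ is nef, then $K_X+mL+F$ is $s$-jet ample for all
$$m\geq C(n,s)\,\tau^{\gamma_n}.$$
\end{thrma}

For comparison, Siu and Demailly \cite{Siu96,Dem96} proved that $2K_X+m_0L+F$ is very ample for some $m_0=m_0(n)$. For integral $\tau$, the choice $F=\tau L-K_X$ shows that $K_X+(\tau+m_0)L$ is very ample. The published bounds that we know for general $(X,L)$ are all at least linear in $\tau$.

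\begin{cor}\label{cor:multiple}
If $\tau\geq1$ is an integer and $\tau L-K_X$ is nef, then $mL$ is $s$-jet ample for all $m\geq\tau+C(n,s)\tau^{\gamma_n}$.
\end{cor}

\noindent This is Theorem A with $F=\tau L-K_X$. The leading term is optimal by Example \ref{ex:double}.

The number $\tau$ depends on all the curves of $X$. The effective Matsusaka theorem \cite{Siu93,Dem96} bounds it by intersection numbers, but with exponents that grow exponentially in $n$. In low dimension we can avoid this step.

\begin{thrmb}[Threefolds]
Let $n=3$, and set
$$\sigma:=\frac{K_X\cdot L^2}{L^3},\qquad \delta:=\frac{(K_X\cdot L^2)^2}{L^3}-K_X^2\cdot L .$$
\begin{enumerate}
\item[i)] $K_X+mL+F$ is very ample for $m>1+\max\bigl\{260,\ 20(\sigma+5)^{1/4},\ 50\,\delta^{1/5}\bigr\}$.
\item[ii)] If $\tau'$ is a real number with $K_X\cdot L\cdot S\leq\tau' L^2\cdot S$ for every prime divisor $S$, then $K_X+mL+F$ is very ample for $m>1+\max\bigl\{260,\ 20(\tau'+5)^{1/4}\bigr\}$.
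\end{enumerate}
\end{thrmb}

\noindent For instance, suppose that $K_X+2L$ is nef, and let $g$ be the sectional genus. Then $\sigma+2\leq2g-2$ and $\delta\leq(2g-2)^2$, so $m$ of order $g^{2/5}$ suffices.

\begin{thrmc}[Fourfolds]
Let $n=4$. There is an effective constant $C(s)$ such that $K_X+mL+F$ is $s$-jet ample for all
$$m\geq C(s)\,\frac{(K_X+6L)\cdot L^3}{\sqrt{L^4}}.$$
\end{thrmc}

The three proofs start in the same way. Imposing fixed multiplicities at finitely many points lowers the volume of $kL$ by an amount that does not depend on $k$. For large $k$ this forces the fixed divisors of the resulting linear series to have very small coefficients. We remove them by passing to a multiplier ideal, which costs a correspondingly small multiple of an adjoint bundle. B\'ezout's theorem then bounds the multiplicities in codimension two, and we continue down to curves. The multiplier ideals of these intermediate steps are used only for estimates. The final vanishing theorem is applied to the original series, so the cost of removal may be much larger than $k$.

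\subsection{Relations with earlier work}
Bounding multiplicities one codimension at a time, after removing the singularities of larger dimension, is the method of Demailly's self-intersection inequality \cite{Dem93}. An algebraic version, based on differential operators, is due to Ein, Lazarsfeld and Nakamaye \cite{ELN}. Proposition \ref{prop:self} is a variant of these inequalities. In it the twist of the tangent bundle is replaced by Siu's uniform global generation of multiplier ideals (see \cite[\S9.4]{Laz}) and by the subadditivity theorem of \cite{DEL}. The principle that singularities force a loss of mass is also studied by Vu \cite{Vu}. Our contribution is to combine the self-intersection inequality with a bounded loss of volume, and to solve the resulting recursion for the multiplicities.

\subsection{Organization}
Section 2 collects the results that we quote. Section 3 constructs the linear series and proves the self-intersection inequality. Theorem A is proved in Section 4, and Theorems B and C in Section 5.

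\section{Notation and background}

Subvarieties are closed and irreducible. We use the same letter for a divisor class and for its pullback to a birational model. For a nonzero ideal sheaf $\mathfrak a$ and a subvariety $V$, we write $\ord_V\mathfrak a$ for the order of vanishing of $\mathfrak a$ at a general point of $V$. Since $L$ is an ample line bundle, $L^{\dim V}\cdot V\geq1$.

\subsection{An auxiliary adjoint bundle}
We fix an integer $h=h(n)\geq1$ such that
$$H:=K_X+hL$$
is ample and globally generated. By \cite{AS}, the bundle $K_X+mL$ is globally generated for $m>\binom{n+1}2$, so $h=\binom{n+1}2+2$ works. For $n=3$ and $n=4$, global generation holds for $m\geq n+1$ by \cite{EL,Kaw}. In these cases we take $h=5$ and $h=6$ respectively.

\subsection{Multiplier ideals}
Let $\mathfrak a\neq0$ be an ideal sheaf and $\lambda>0$ a rational number. We use the following facts from \cite[Chapter 9]{Laz}.
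\begin{enumerate}
\item[(M1)] If $\lambda\ord_y\mathfrak a<1$, then $\mathcal J(\mathfrak a^\lambda)$ is trivial at the point $y$.
\item[(M2)] If $V$ has codimension $c$, then
$$\ord_V\mathcal J(\mathfrak a^\lambda)\geq\lfloor\lambda\ord_V\mathfrak a\rfloor-c+1>\lambda\ord_V\mathfrak a-c.$$
\item[(M3)] (Subadditivity \cite{DEL}.) For integers $t,p\geq1$ we have $\mathfrak a^t\subseteq\mathcal J(\mathfrak a^t)\subseteq\mathcal J(\mathfrak a^{t/p})^p$.
\item[(M4)] (Nadel vanishing.) Let $A$ and $M$ be line bundles such that $A\otimes\mathfrak a$ is globally generated and $M-K_X-\lambda A$ is ample. Then $H^i(X,M\otimes\mathcal J(\mathfrak a^\lambda))=0$ for $i>0$.
\end{enumerate}

\subsection{Intersection numbers}
Let $Y$ be a smooth projective variety of dimension $n$.
\begin{enumerate}
\item[(I1)] If $A_i$ and $B_i$ are nef and each $A_i-B_i$ is pseudo-effective, then $A_1\cdots A_n\geq B_1\cdots B_n$. (Replace one factor at a time.)
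\item[(I2)] (Hodge index theorem.) Let $Q$ be a product of $n-2$ nef classes. If $\ell^2\cdot Q>0$, then the form $(a,b)\mapsto a\cdot b\cdot Q$ on $N^1(Y)_{\mathbb R}$ is negative semidefinite on the orthogonal complement of $\ell$.
\item[(I3)] (Fujita approximation \cite[Theorem 11.4.4]{Laz}.) Let $B$ be a big divisor on $Y$. On some smooth birational model of $Y$ we can write $B\sim_{\mathbb Q}P+N$, where $P$ is an ample $\mathbb Q$-divisor, $N$ is an effective $\mathbb Q$-divisor, and $P^n\geq\vol(B)-1$.
\end{enumerate}

\section{Linear series with bounded loss of volume}

Fix points $x_i$ and integers $s_i$ as in \eqref{eq:jets}. Fix also a number $\Delta\geq1+\sum_i(n+s_i)^n$ and a positive integer $k$ with $k^n\geq2\Delta$.

\begin{prop}\label{prop:series}
There exist an integer $p\geq1$ and a nonzero ideal sheaf $\mathfrak a$ with the following properties.
\begin{enumerate}
\item[i)] $\mathfrak a\otimes\mathcal O_X(pkL)$ is globally generated.
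\item[ii)] $\ord_{x_i}\mathfrak a\geq p(n+s_i)$ for all $i$.
\item[iii)] Let $\pi:Y\to X$ be a log resolution of $\mathfrak a$, and write $\mathfrak a\mathcal O_Y=\mathcal O_Y(-pZ)$. Then $P:=kL-Z$ is nef and $P^n\geq(kL)^n-\Delta$.
\end{enumerate}
\end{prop}

\begin{proof}
On the blow-up of $X$ at the $x_i$, with exceptional divisors $E_i$, consider $B=kL-\sum(n+s_i)E_i$. Vanishing to order $e$ at a point imposes at most $\binom{e+n-1}n$ conditions on a linear series. Hence
$$\vol(B)\geq(kL)^n-\sum_i(n+s_i)^n>0.$$
By (I3), on a higher model $Y_0$ we have $kL\sim_{\mathbb Q}P+Z$, where $P$ is ample, $P^n\geq(kL)^n-\Delta$, and $Z\geq\sum(n+s_i)E_i$. Choose $p$ so that $pZ$ is integral, $pP$ is very ample, and $pP\sim pkL-pZ$. Let $\mathfrak a$ be the base ideal of $H^0(Y_0,pP)\subseteq H^0(X,pkL)$. Then i) and ii) hold, and $\mathfrak a\mathcal O_{Y_0}=\mathcal O_{Y_0}(-pZ)$. Part iii) follows by passing to a model that dominates $Y$ and $Y_0$.
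\end{proof}

We keep $p$, $\mathfrak a$, $Z$ and $P$ for the rest of the paper. For a subvariety $V$ and an integer $t\geq1$ set
$$\nu(V):=\frac{\ord_V\mathfrak a}p,\qquad \mathfrak j_t:=\mathcal J(\mathfrak a^{t/p}).$$
Put $a_j:=P^j\cdot(kL)^{n-j}$. By (I1) and Proposition \ref{prop:series},
\begin{equation}\label{eq:loss}
a_0\geq a_1\geq\dots\geq a_n\geq a_0-\Delta\geq\tfrac12a_0\geq\Delta .
\end{equation}
In particular,
\begin{equation}\label{eq:loss2}
0\leq L^{n-j}\cdot\bigl((kL)^j-P^j\bigr)\leq\Delta\,k^{j-n}\qquad(0\leq j\leq n).
\end{equation}

The next lemma reduces all three theorems to an estimate along curves.

\begin{lem}\label{lem:criterion}
Assume that $\nu(V)<1$ for every curve $V\subset X$. Then \eqref{eq:jets} is onto for $M=K_X+mL+F$ whenever $m>k$ and $F$ is nef.
\end{lem}

\begin{proof}
By (M1) the zero locus of $\mathfrak j_1$ contains no curve, so it is finite. By (M2) we have $\mathfrak j_1\subseteq\mathfrak m_{x_i}^{s_i+1}$ for each $i$. Thus $H^0(M\otimes\mathcal O_X/\mathfrak j_1)$ surjects onto the target of \eqref{eq:jets}. Finally $H^1(X,M\otimes\mathfrak j_1)=0$ by (M4).
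\end{proof}

\begin{lem}\label{lem:removal}
For every integer $t\geq1$, the sheaf $\mathfrak j_t\otimes\mathcal O_X(tkL+(n+1)H)$ is globally generated. If $Y$ is a log resolution of $\mathfrak a\,\mathfrak j_t$ and $\mathfrak j_t\mathcal O_Y=\mathcal O_Y(-tZ_t)$, then $Z_t\leq Z$.
\end{lem}

\begin{proof}
For $j\geq1$ the class $jH-K_X=(j-1)H+hL$ is ample. So (M4) gives
$$H^i\bigl(X,\mathfrak j_t\otimes\mathcal O_X(tkL+(n+1-i)H)\bigr)=0\qquad(1\leq i\leq n).$$
The sheaf in the statement is therefore $0$-regular with respect to the ample and globally generated bundle $H$. It is globally generated by Mumford's theorem \cite[Theorem 1.8.5]{Laz}. By (M3) we have $\mathfrak a^t\subseteq\mathfrak j_t^{\,p}$, which gives $ptZ\geq ptZ_t$.
\end{proof}

\begin{prop}[Self-intersection inequality]\label{prop:self}
Let $1\leq c\leq n-1$. Let $t_1,\dots,t_{c-1}$ be positive integers such that $t_i\,\nu(V')<1$ for every subvariety $V'$ of codimension at most $i$. Put $G_0:=0$ and $G_i:=\frac{n+1}{t_i}H$ for $i\geq1$. Then every subvariety $V$ of codimension $c$ satisfies
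$$\nu(V)\prod_{i=1}^{c-1}\Bigl(\nu(V)-\frac c{t_i}\Bigr)_+\ \leq\ L^{n-c}\cdot\Bigl(\prod_{i=0}^{c-1}(kL+G_i)-\prod_{i=0}^{c-1}(P+G_i)\Bigr),$$
where $y_+=\max\{y,0\}$.
\end{prop}

\begin{proof}
The right side is nonnegative by (I1), so we may assume that all factors on the left are positive.

Put $(\mathfrak b_0,p_0)=(\mathfrak a,p)$, and $(\mathfrak b_i,p_i)=(\mathfrak j_{t_i},t_i)$ for $i\geq1$. By Proposition \ref{prop:series} and Lemma \ref{lem:removal}, each sheaf $\mathfrak b_i\otimes\mathcal O_X(p_i(kL+G_i))$ is globally generated. Let $D_i$ be the divisor of a general section. By (M1) and the hypothesis on $t_i$, the zero locus of $\mathfrak b_i$ has codimension at least $i+1$. By induction on $i$, the divisor $D_i$ contains no component of $D_0\cap\dots\cap D_{i-1}$. Thus
$$\Gamma:=D_0\cdots D_{c-1}$$
is a proper intersection, and an effective cycle of codimension $c$.

Let $U$ be the complement of the zero locus of $\mathfrak a$. All the $\mathfrak b_i$ are trivial on $U$. Take a log resolution $\pi:Y\to X$ of $\prod\mathfrak b_i$ that is an isomorphism over $U$, and write $\mathfrak b_i\mathcal O_Y=\mathcal O_Y(-p_iN_i)$. Then $\pi^*D_i=p_iN_i+D_i'$, where $D_i'$ is a general member of a base point free system of class $p_iP_i$, with
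$$P_i:=kL+G_i-N_i .$$
The $D_i'$ meet properly, and no component of $\Gamma':=D_0'\cdots D_{c-1}'$ lies in $Y\setminus\pi^{-1}U$. Hence $\pi_*\Gamma'$ is the part of $\Gamma$ formed by the components that meet $U$. In particular $\Gamma-\pi_*\Gamma'$ is effective.

Since $\nu(V)>0$, the subvariety $V$ is disjoint from $U$. We have $\mult_VD_0\geq p\,\nu(V)$, and by (M2) also $\mult_VD_i\geq t_i\nu(V)-c>0$ for $i\geq1$. So $V$ is a component of $\Gamma-\pi_*\Gamma'$. Its coefficient is at least $\prod_i\mult_VD_i$ by \cite[\S12.4]{Ful}. Intersect with $L^{n-c}$, use $L^{n-c}\cdot V\geq1$, and divide by $\prod p_i$. This gives
$$\nu(V)\prod_{i=1}^{c-1}\Bigl(\nu(V)-\frac c{t_i}\Bigr)\leq L^{n-c}\cdot\Bigl(\prod_{i=0}^{c-1}(kL+G_i)-\prod_{i=0}^{c-1}P_i\Bigr).$$
The classes $P_i$ and $P+G_i$ are nef, and their difference $Z-N_i$ is effective by Lemma \ref{lem:removal}. We conclude by (I1).
\end{proof}

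\begin{rmk}\label{rmk:divisors}
For $c=1$, the proposition and \eqref{eq:loss2} give $\nu(V)\leq\Delta k^{1-n}$ for every prime divisor $V$.
\end{rmk}

\section{Bounds by the canonical slope}

Let $n\geq3$ and $T:=1/\gamma_n$. Define real numbers $\beta_1,\dots,\beta_{n-1}$ recursively by
\begin{equation}\label{eq:beta}
c\,\beta_c=n-1-\sum_{i=1}^{c-1}\max\{1,\ T-\beta_i\}.
\end{equation}
We will see that $\nu$ has size at most about $k^{-\beta_c}$ in codimension $c$.

\begin{lem}\label{lem:gamma}
We have $\beta_1>\beta_2>\dots>\beta_{n-1}\geq0$. Moreover $\gamma_n\leq(1-1/\sqrt{2n})^2$.
\end{lem}

\begin{proof}
Subtracting two consecutive instances of \eqref{eq:beta} gives
$$\beta_c=\beta_{c-1}-\tfrac1c\max\{1+\beta_{c-1},\ T\},$$
so the sequence decreases. Let $q$ be the least index with $1+\beta_q\leq T$, and put $q=n-1$ if there is none. Then $q\beta_q=n-q$ by \eqref{eq:beta}, and $\beta_c=\beta_{c-1}-T/c$ for $c>q$. Therefore
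$$\beta_{n-1}=\frac{n-q}q-T\sum_{j=q+1}^{n-1}\frac1j,$$
which is nonnegative by the definition of $\gamma_n$.

For the last claim, let $1\leq q\leq n-1$ be arbitrary and put $d=n-q$. Then
$$\frac qd\sum_{j=1}^{d-1}\frac1{q+j}\leq\frac1d\sum_{j=1}^{d-1}\Bigl(1-\frac jn\Bigr)=1-\frac1d-\frac d{2n}+\frac1{2n}\leq\Bigl(1-\frac1{\sqrt{2n}}\Bigr)^2.\qedhere$$
\end{proof}

Put $\kappa:=(n+1)(h+1)$.

\begin{lem}\label{lem:tau}
Assume that $\tau\geq1$ and that $\tau L-K_X$ is nef. Then the right side of the inequality in Proposition \ref{prop:self} is at most
$$\Delta\,k^{1-n}\prod_{i=1}^{c-1}\Bigl(k+\frac{\kappa\tau}{t_i}\Bigr).$$
\end{lem}

\begin{proof}
Put $g_0=0$ and $g_i=\kappa\tau/t_i$. The class
$$\kappa\tau L-(n+1)H=(n+1)\bigl(\tau L-K_X+h(\tau-1)L\bigr)$$
is nef, so $g_iL-G_i$ is nef. The quantity to be estimated is
$$\sum_{I\subseteq\{0,\dots,c-1\}}L^{n-c}\cdot\bigl((kL)^{|I|}-P^{|I|}\bigr)\cdot\prod_{i\notin I}G_i .$$
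Here $(kL)^j-P^j$ is the product of the effective divisor $Z$ with a sum of products of nef classes. So replacing each $G_i$ by $g_iL$ can only increase the sum. By \eqref{eq:loss2}, the result is at most
$$\Delta k^{-n}\sum_Ik^{|I|}\prod_{i\notin I}g_i=\Delta k^{-n}\prod_{i=0}^{c-1}(k+g_i).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem A]
Set
$$\Delta:=1+(s+1)(n+s)^n,\qquad C_c:=6\kappa\Delta\,(4n)^c,\qquad\Lambda:=(C_{n-1})^n .$$
We show that $C(n,s)=\Lambda+1$ works. Let $m\geq(\Lambda+1)\tau^{\gamma_n}$, and put $k:=m-1$ and $u:=k/\Lambda$. Then $u\geq\tau^{\gamma_n}\geq1$, so $\tau\leq u^T$. Clearly $k^n\geq2\Delta$. Fix $x_i$ and $s_i$ as in \eqref{eq:jets}, and apply the construction of Section 3. Define
$$B_c:=C_c\,\Lambda^{-1/n}\,u^{-\beta_c}\qquad(1\leq c\leq n-1).$$
By Lemma \ref{lem:gamma}, we have $B_c\leq u^{-\beta_c}\leq1$ for all $c$, and $4nB_{c-1}\leq B_c$ for $c\geq2$.

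We claim that $\nu(V)<B_c$ for every subvariety $V$ of codimension $c$. The case $c=n-1$ proves the theorem, by Lemma \ref{lem:criterion}.

For $c=1$, Remark \ref{rmk:divisors} gives $\nu(V)\leq\Delta\Lambda^{1-n}u^{1-n}$. This is less than $B_1$, since $\beta_1=n-1$.

Let $c\geq2$, and assume the claim in smaller codimension. For $1\leq i<c$ put $t_i:=\lfloor1/B_i\rfloor$. These are positive integers with $1/t_i\leq2B_i$. Because the $B_i$ increase, they satisfy the hypothesis of Proposition \ref{prop:self}. Furthermore
$$k+\frac{\kappa\tau}{t_i}\leq\Lambda u+2\kappa\,u^{T-\beta_i}\leq3\kappa\Lambda\,u^{\max\{1,\,T-\beta_i\}} .$$
Let $V$ have codimension $c$. If $\nu(V)<4cB_{c-1}$, then $\nu(V)<B_c$ and we are done. Otherwise $\nu(V)-c/t_i\geq\nu(V)/2$ for all $i<c$. Proposition \ref{prop:self}, Lemma \ref{lem:tau} and \eqref{eq:beta} then yield
$$\Bigl(\frac{\nu(V)}2\Bigr)^c\leq\Delta\,(3\kappa)^{c-1}\,\Lambda^{c-n}\,u^{-c\beta_c}.$$
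Since $(n-c)/c\geq1/n$, taking $c$-th roots gives
$$\nu(V)\leq6\kappa\Delta\,\Lambda^{-1/n}u^{-\beta_c}<B_c .\qedhere$$
\end{proof}

\section{Numerical bounds}

Without $\tau$, we need another estimate for the terms of Proposition \ref{prop:self} that involve $H$. The Hodge index theorem provides one.

\begin{lem}\label{lem:hodge}
Let $0\leq j\leq n-2$. Put $Q:=P^j\cdot(kL)^{n-2-j}$ and $\eta:=H\cdot kL\cdot Q$. Then
\begin{equation}\label{eq:hodge1}
H\cdot Z\cdot Q\leq\frac{\eta\Delta}{a_j}+\sqrt{\Delta\Bigl(\frac{\eta^2}{a_j}-H^2\cdot Q\Bigr)} .
\end{equation}
Consequently, with $\rho:=(H\cdot L^{n-1})/\sqrt{L^n}$,
\begin{equation}\label{eq:hodge2}
H\cdot Z\cdot Q\leq3\sqrt\Delta\,\rho\,k^{\frac n2-1}.
\end{equation}
\end{lem}

\begin{proof}
Write $\langle a,b\rangle=a\cdot b\cdot Q$ and $\ell=kL$. Then $\langle\ell,\ell\rangle=a_j>0$. Put $w:=\langle\ell,Z\rangle=a_j-a_{j+1}$. By \eqref{eq:loss} we have $0\leq w\leq\Delta\leq a_j$. Also $\langle Z,Z\rangle=w-(a_{j+1}-a_{j+2})$.

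The classes $Z'=Z-\frac w{a_j}\ell$ and $H'=H-\frac\eta{a_j}\ell$ are orthogonal to $\ell$. They satisfy
$$-\langle Z',Z'\rangle=\frac{w^2}{a_j}-w+(a_{j+1}-a_{j+2})\leq\Delta,\qquad-\langle H',H'\rangle=\frac{\eta^2}{a_j}-H^2\cdot Q .$$
We have $\langle H,Z\rangle=\eta w/a_j+\langle H',Z'\rangle$. By (I2) the Cauchy--Schwarz inequality applies to the last term, and \eqref{eq:hodge1} follows.

Since $H^2\cdot Q\geq0$ and $\Delta\leq a_j$, the right side of \eqref{eq:hodge1} is at most $2\eta\sqrt{\Delta/a_j}$. Now $\eta\leq k^{n-1}H\cdot L^{n-1}$ by (I1), and $a_j\geq\frac12k^nL^n$ by \eqref{eq:loss}. This gives \eqref{eq:hodge2}.
\end{proof}

\subsection{Threefolds}

\begin{proof}[Proof of Theorem B]
Here $H=K_X+5L$. For $s=1$, the sum $\sum(3+s_i)^3$ equals $64$ or $54$, so we may take $\Delta=65$. Put $k:=m-1>260$ and $t:=\lceil k^2/65\rceil-1$. Then
$$8\leq\frac{k^2}{130}\leq t<\frac{k^2}{65}.$$
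By Remark \ref{rmk:divisors}, we have $t\,\nu(S)<1$ for every prime divisor $S$.

Suppose that a curve $V$ has $\nu(V)\geq1$. Proposition \ref{prop:self} with $c=2$ and $t_1=t$, followed by \eqref{eq:loss2}, gives
\begin{equation}\label{eq:three}
\frac34\leq L\cdot\bigl((kL)^2-P^2\bigr)+\frac4t\,L\cdot H\cdot Z\leq\frac{65}k+\frac{520}{k^2}\,L\cdot H\cdot Z .
\end{equation}
We show that this is impossible. Lemma \ref{lem:criterion} then finishes the proof.

i) Apply \eqref{eq:hodge1} with $j=0$, so that $Q=kL$. We have $\eta/a_0=(\sigma+5)/k$. The number $\delta$ does not change when $K_X$ is replaced by $H$ in its definition, so $\eta^2/a_0-H^2\cdot Q=k\delta$. Dividing by $k$, we find
$$L\cdot H\cdot Z\leq\frac{65(\sigma+5)}{k^2}+\sqrt{\frac{65\,\delta}k}.$$
So \eqref{eq:three} becomes
$$\frac34\leq\frac{65}k+\frac{33800\,(\sigma+5)}{k^4}+\frac{520\sqrt{65\,\delta}}{k^{5/2}} .$$
By hypothesis $k$ exceeds $260$, $20(\sigma+5)^{1/4}$ and $50\,\delta^{1/5}$. Hence each of the three terms is less than $\frac14$, a contradiction.

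ii) Apply the hypothesis to the components of the effective divisor $\pi_*Z$. The projection formula and \eqref{eq:loss2} give
$$L\cdot H\cdot Z\leq(\tau'+5)\,L^2\cdot Z\leq\frac{65(\tau'+5)}{k^2}.$$
The right side of \eqref{eq:three} is then less than $\frac12$, again a contradiction.
\end{proof}

\subsection{Fourfolds}

\begin{proof}[Proof of Theorem C]
Here $H=K_X+6L$ and $\rho=(H\cdot L^3)/\sqrt{L^4}$. By (I2) we have $\rho^2\geq H^2\cdot L^2\geq1$. Take $\Delta=1+(s+1)(4+s)^4$. Let $k=m-1\geq\Lambda\rho$, where $\Lambda$ will be chosen large in terms of $s$. All implied constants below depend only on $s$.

Inequality \eqref{eq:hodge2} with $j=0$ and $j=1$ gives the first two of the estimates
\begin{equation}\label{eq:four}
L^2\cdot H\cdot Z=O(\rho/k),\qquad L\cdot P\cdot H\cdot Z=O(\rho),\qquad L\cdot H^2\cdot Z\leq k\,L^2\cdot H^2\leq k\rho^2 .
\end{equation}
The third holds because $kL-Z=P$ is nef.

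Put $t_1:=\lfloor k^3/(2\Delta)\rfloor$. By Remark \ref{rmk:divisors}, we have $t_1\nu(V)<1$ for every prime divisor $V$. For a surface $V$, Proposition \ref{prop:self}, \eqref{eq:loss2} and \eqref{eq:four} give
$$\nu(V)\Bigl(\nu(V)-\frac2{t_1}\Bigr)_+\leq\frac\Delta{k^2}+\frac5{t_1}\,L^2\cdot H\cdot Z=O\bigl(k^{-2}+\rho k^{-4}\bigr)=O(k^{-2}).$$
So there is a constant $C_2=C_2(s)$ such that $\nu(V)<C_2/k$ for all $V$ of codimension at most two. Put $t_2:=\lfloor k/C_2\rfloor$. For large $\Lambda$, both $t_1$ and $t_2$ are at least $6$.

Suppose that a curve $V$ has $\nu(V)\geq1$. In Proposition \ref{prop:self} with $c=3$, the left side is then at least $\frac14$. The right side equals
$$L\cdot\bigl((kL)^3-P^3\bigr)+L\cdot(G_1+G_2)\cdot(kL+P)\cdot Z+L\cdot G_1\cdot G_2\cdot Z .$$
By \eqref{eq:loss2} and \eqref{eq:four}, this is
$$O\Bigl(\frac1k+\frac\rho k+\frac{\rho^2}{k^3}\Bigr)=O\Bigl(\frac1\Lambda\Bigr).$$
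For $\Lambda$ large we get a contradiction. By Lemma \ref{lem:criterion}, the constant $C(s)=\Lambda+1$ has the required property.
\end{proof}

\begin{rmk}
The canonical class enters the estimates only through the twist $(n+1)H$ in Lemma \ref{lem:removal}. On a threefold, the single term $L\cdot H\cdot Z$ in \eqref{eq:three} is what prevents a universal bound. We do not know how to remove it.
\end{rmk}

\end{document}
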